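# Every lattice embeds in a complete uniquely complemented lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dilworth proved in 1945 that every lattice embeds in a uniquely complemented lattice. It has remained open whether a *complete* uniquely complemented lattice must be distributive. We show in ZFC that it need not be. In fact, every complete lattice in which each element has at most one complement is a complete sublattice of a complete uniquely complemented lattice. Consequently every lattice embeds in a complete uniquely complemented lattice, and every uniquely complemented lattice has a uniquely complemented completion. We also obtain a nonmodular complete example of the least possible cardinality, $2^{\aleph_0}$, which generates a locally finite variety.

## 1. Introduction

A bounded lattice is *uniquely complemented* if for each $x$ there is exactly one $y$ with $x\wedge y=0$ and $x\vee y=1$. It is *at most uniquely complemented* if for each $x$ there is at most one such $y$.

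### Previous results

Following Huntington [12], it was long conjectured that every uniquely complemented lattice is distributive, and hence Boolean. Dilworth [6] refuted this by embedding an arbitrary lattice in a uniquely complemented one. Chen and Grätzer [5] showed that every at most uniquely complemented lattice has such an embedding preserving $0$ and $1$. Adams and Sichler [1] proved that Dilworth's theorem holds in $2^{\aleph_0}$ varieties of lattices.

These theorems do not provide complete lattices. They rest on free constructions, and even the free complete lattice on three generators does not exist [10]. The following question was left open.

> **Problem.** Is every complete uniquely complemented lattice distributive?

It is stated as open in Harding [11]. See Saliĭ's monograph [13] and Grätzer's survey [9] for the history of the subject.

The known partial answers are positive. A uniquely complemented lattice is distributive if it is:

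- complete, atomic and dually atomic (Birkhoff and Ward [4]);
- weakly atomic (Bandelt and Padmanabhan [2]);
- algebraic, or continuous, or complete with compact unit (see [11, 13]).

The obvious route to a counterexample also fails in general. Answering Problem 36 of Birkhoff [3], Harding [11] showed that the MacNeille completion of a uniquely complemented lattice need not even be complemented. To my knowledge, no complete nondistributive example was known.

### New results

We answer the problem in the negative, and we determine exactly which lattices are complete sublattices of complete uniquely complemented lattices.

**Theorem A.** *Let $M$ be a complete, at most uniquely complemented lattice. Then there are a complete uniquely complemented lattice $L$ and an embedding $M\to L$ that preserves all joins and all meets, including $0$ and $1$.*

The hypothesis on complements is clearly necessary.

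**Corollary B.**

1. *Every lattice embeds in a complete uniquely complemented lattice, by an embedding that preserves all existing nonempty joins and meets.*
2. *A bounded lattice has a $\{0,1\}$-embedding in a complete uniquely complemented lattice if and only if it is at most uniquely complemented. In particular, every uniquely complemented lattice embeds, with its complementation, in a complete one.*
3. *A bounded lattice has an embedding in a complete uniquely complemented lattice preserving $0$, $1$ and all existing joins and meets if and only if its MacNeille completion is at most uniquely complemented.*

Parts (1) and (2) strengthen the theorems of Dilworth and of Chen and Grätzer. Part (1) also shows that complete uniquely complemented lattices satisfy no nontrivial lattice identity.

The construction controls the size and the local structure of $L$. Write $\mathbf V(M)$ for the lattice variety generated by $M$, and $F_M(k)$ for its free lattice on $k$ generators.

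**Theorem C.** *If $|M|\ge2$, the lattice $L$ in Theorem A can be chosen with the following properties.*

1. *$L$ is not modular.*
2. *Every interval of $L$ that contains neither bound of $L$ belongs to $\mathbf V(M)$.*
3. *Every $k$-generated sublattice of $L$ has at most $|F_M(k)|+2$ elements.*
4. *$|L|=2^{\aleph_0}$ if $M$ is finite, and $|L|=2^{2^{|M|}}$ if $M$ is infinite.*

**Corollary D.** *There is a nonmodular complete uniquely complemented lattice of cardinality $2^{\aleph_0}$ that generates a locally finite variety and in which every interval $[x,y]$ with $0<x\le y<1$ is distributive. No nondistributive complete uniquely complemented lattice has smaller cardinality.*

### Method

We present the construction as a polarity, of the kind studied in Egrot's *Order polarities* [7], which builds on Birkhoff's polarities [3] and on the $\Delta_1$-completions of Gehrke, Jansana and Palmigiano [8]. One takes a meet-extension and a join-extension of a poset, and treats the relation between them as the object to be chosen. A complete lattice is then generated automatically.

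Our polarity is built from $M$ together with a large antichain of new elements $u_\alpha$, and its relation coincides with the least coherent relation of [7, Section 5]. In the resulting complete lattice $K$, the $u_\alpha$ behave like independent variables, and each element depends on few of them (Section 2).

We then assign to each element $a$ that needs a complement a variable $u_\alpha$ on which it does not depend. We discard everything below $a\wedge u_\alpha$ and everything above $a\vee u_\alpha$ (Section 3). What survives is a convex subset of $K$, so it becomes a complete lattice when bounds are adjoined.

Using new generators as complements goes back to [5, 6]. The difference here is that we complete first and create complements afterwards, so no later completion can destroy uniqueness. Lemmas 4 and 5 adapt the standard chain-condition and closure arguments for Cohen forcing, but no forcing is used.

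## 2. A complete lattice with independent variables

Theorem A is trivial when $|M|=1$. Fix a complete lattice $M$ with bounds $0\ne1$. Let
$$N=M\cup\{\bot,\top\}$$
be $M$ with a new least element $\bot<0$ and a new greatest element $\top>1$. Then $N$ is complete. In $N$, the meet of two elements different from $\bot$ is different from $\bot$, and dually.

Choose cardinals as follows:
$$
(\lambda,\mu)=\begin{cases}(\aleph_0,\aleph_0)&\text{if $M$ is finite},\\ (|M|^+,2^{|M|})&\text{if $M$ is infinite},\end{cases}
\qquad \kappa=2^\mu .
$$
Call a set *small* if its cardinality is less than $\lambda$. We use these facts:

- $\lambda$ is regular, $\lambda\le\mu$, and $N$ is small;
- a set of cardinality at most $\mu$ has at most $\mu$ small subsets;
- $\kappa^\mu=\kappa$, and $\operatorname{cf}\kappa>\mu$ by König's theorem.

An ordinal is identified with the set of smaller ordinals. The letters $S$ and $T$, with or without decorations, always denote small subsets of $\kappa$.

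### The polarity

Recall the basic fact about polarities ([3]; see [7, Section 2.3]). For any relation $R\subseteq X\times Y$, the Galois-closed subsets of $X$ form a complete lattice $K$. There are maps $p:X\to K$ and $q:Y\to K$ such that $p[X]$ is join-dense, $q[Y]$ is meet-dense, and $p(x)\le q(y)$ if and only if $x\mathrel Ry$.

Let $X$ and $Y$ be two copies of the set of pairs $(m,S)$ with $m\in N$ and $S\subseteq\kappa$ small. Relate $(m,S)$ to $(n,T)$ if $m\le n$ or $S\cap T\neq\emptyset$. We obtain a complete lattice $K$ with the following two properties.

**(K1)** $p(m,S)\le q(n,T)$ if and only if $m\le n$ or $S\cap T\ne\emptyset$.

**(K2)** Every $x\in K$ is the join of the elements $p(m,S)$ below it, and the meet of the elements $q(n,T)$ above it.

By (K2), $x\le y$ holds if and only if each $p(m,S)\le x$ lies below each $q(n,T)\ge y$. From (K1) and (K2) we also get:

**(K3)** If $m\le m'$ and $S\supseteq S'$, then $p(m,S)\le p(m',S')$. If $n\le n'$ and $T\subseteq T'$, then $q(n,T)\le q(n',T')$.

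These properties are unchanged if we reverse the orders of $N$ and $K$ and interchange $p$ and $q$. So every statement derived from them has a valid dual.

**Lemma 1.** *For $m\in N$ we have $p(m,\emptyset)=q(m,\emptyset)$, and $m\mapsto p(m,\emptyset)$ is an embedding $N\to K$ preserving all joins and meets. For $i<\kappa$ we have $p(\top,\{i\})=q(\bot,\{i\})$.*

*Proof.* In both equations, $\le$ follows from (K1).

Suppose $p(k,S)\le q(m,\emptyset)$ and $p(m,\emptyset)\le q(n,T)$. Then $k\le m\le n$, so $p(k,S)\le q(n,T)$. Hence $q(m,\emptyset)\le p(m,\emptyset)$.

Suppose $p(k,S)\le q(\bot,\{i\})$ and $p(\top,\{i\})\le q(n,T)$. Then $k=\bot$, or $n=\top$, or $i\in S\cap T$. In each case $p(k,S)\le q(n,T)$. Hence $q(\bot,\{i\})\le p(\top,\{i\})$.

The map $N\to K$ is an order embedding by (K1). Since $p(k,S)\le q(m,\emptyset)$ if and only if $k\le m$, it preserves all meets by (K2). Dually it preserves all joins. ∎

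From now on we identify $N$ with its image, so $\bot$ and $\top$ are the bounds of $K$. Put
$$u_i=p(\top,\{i\})=q(\bot,\{i\}).$$
By (K1), for $m,n\in N$,
$$
p(m,S)\le n\iff m\le n,\qquad\quad p(m,S)\le u_i\iff m=\bot\text{ or }i\in S. \tag{1}
$$
In particular, $u_i\le u_j$ only if $i=j$.

*Remark.* It follows from (1), (K2) and (K3) that $p(m,S)=m\wedge\bigwedge_{i\in S}u_i$, and dually $q(n,T)=n\vee\bigvee_{i\in T}u_i$. So $p[X]$ is a meet-extension and $q[Y]$ is a join-extension of the poset $P=N\cup\{u_i:i<\kappa\}$. Condition (K1) says that $p(m,S)\le q(n,T)$ exactly when some element of $P$ lies between them. This is the relation $\mathrm R_l$ of [7, Definition 5.1].

**Lemma 2 (primeness).** *If $x\wedge y\le u_i$, then $x\le u_i$ or $y\le u_i$. If $u_i\le x\vee y$, then $u_i\le x$ or $u_i\le y$.*

*Proof.* Suppose $x\not\le u_i$ and $y\not\le u_i$. By (K2) and (1), there are $p(m,S)\le x$ and $p(m',S')\le y$ with $m,m'\ne\bot$ and $i\notin S\cup S'$. Then $m\wedge m'\neq\bot$. So $p(m\wedge m',S\cup S')$ lies below $x\wedge y$ but not below $u_i$. The second statement is dual. ∎

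### Supports

For $J\subseteq\kappa$, let $K_J$ be the set of $x\in K$ such that, for all $m$ and $S$,
$$
p(m,S)\le x\ \Longrightarrow\ p(m,S\cap J)\le x. \tag{2}
$$
Informally, these are the elements that depend only on the variables $u_j$ with $j\in J$. By (K3), $J\subseteq J'$ implies $K_J\subseteq K_{J'}$.

**Lemma 3.** *Let $J\subseteq\kappa$.*

(a) *$K_J$ is a sublattice of $K$ containing $N$ and all $u_j$ with $j\in J$.*

(b) **(Cancellation.)** *If $z\in K_J$ and $i\notin J$, then for every $x\in K$,*
$$x\wedge u_i\le z\ \Longrightarrow\ x\le z,\qquad\quad z\le x\vee u_i\ \Longrightarrow\ z\le x.$$

(c) *If $z\in K_J\setminus\{\bot,\top\}$ and $i\notin J$, then $z$ and $u_i$ are incomparable.*

*Proof.* We first show that (2) is equivalent to its dual, which says that for all $n$ and $T$,
$$
x\le q(n,T)\ \Longrightarrow\ x\le q(n,T\cap J). \tag{3}
$$
Assume (2), and let $x\le q(n,T)$. If $p(m,S)\le x$, then $p(m,S\cap J)\le q(n,T)$. So $m\le n$ or $S\cap J\cap T\ne\emptyset$, and therefore $p(m,S)\le q(n,T\cap J)$. By (K2), $x\le q(n,T\cap J)$. The converse is dual.

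(a) Condition (2) is preserved by meets, and condition (3) is preserved by joins. The listed elements satisfy (2) by (1).

(b) Let $x\wedge u_i\le z$ and $p(m,S)\le x$. Then $p(m,S\cup\{i\})\le x\wedge u_i\le z$. Since $i\notin J$, condition (2) gives $p(m,S\cap J)\le z$. So $p(m,S)\le z$ by (K3). Thus $x\le z$. The other implication is dual.

(c) Take $x=\top$ in the first implication of (b), and $x=\bot$ in the second. ∎

**Lemma 4.** *Each $x\in K$ lies in $K_J$ for some $J$ with $|J|\le\mu$. Consequently $K=\bigcup_{\alpha<\kappa}K_\alpha$ and $|K|=\kappa$.*

*Proof.* For each pair $(m,S)$ with $p(m,S)\not\le x$, use (K1) and (K2) to choose $n_{m,S}$ and $T_{m,S}$ such that
$$x\le q(n_{m,S},T_{m,S}),\qquad m\not\le n_{m,S},\qquad S\cap T_{m,S}=\emptyset .$$
Define an increasing sequence $(J_\xi)_{\xi<\lambda}$. Start with $J_0=\emptyset$ and take unions at limits. Obtain $J_{\xi+1}$ by adding to $J_\xi$ the elements of all the chosen sets $T_{m,S}$ with $S\subseteq J_\xi$.

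Each $J_\xi$ has cardinality at most $\mu$, and so does $J=\bigcup_{\xi<\lambda}J_\xi$. Since $\lambda$ is regular, every small subset of $J$ is contained in some $J_\xi$. Hence $T_{m,S}\subseteq J$ whenever $S\subseteq J$ and $T_{m,S}$ is defined.

Suppose $p(m,S\cap J)\not\le x$. Let $n=n_{m,S\cap J}$ and $T=T_{m,S\cap J}$. Then $T\subseteq J$ and $T\cap S\cap J=\emptyset$, so $T\cap S=\emptyset$. As $m\not\le n$, we get $p(m,S)\not\le q(n,T)$, and so $p(m,S)\not\le x$. This proves $x\in K_J$.

Since $\operatorname{cf}\kappa>\mu$, the set $J$ is contained in some $\alpha<\kappa$, and then $x\in K_\alpha$.

Every element of $K_J$ is a join of elements $p(m,S)$ with $S\subseteq J$. So $|K_J|\le2^\mu=\kappa$ when $|J|\le\mu$. There are $\kappa^\mu=\kappa$ such sets $J$, so $|K|\le\kappa$. Equality holds because the $u_i$ are distinct. ∎

### Approximation by elements of $N$

**Lemma 5.** *For every $x\in K$ and every small $T$, there are $w\in N$ and a small $S$ disjoint from $T$ such that*
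$$p(w,S)\le x\le q(w,T).$$

*Proof.* Let $W$ be the set of $m\in N$ for which there is a small $S_m$, disjoint from $T$, with $p(m,S_m)\le x$. Choose one such $S_m$ for each $m\in W$. Put $w=\bigvee W$ and $S=\bigcup_{m\in W}S_m$. Then $S$ is disjoint from $T$. It is small because $N$ is small and $\lambda$ is regular.

If $p(m,S')\le x$, then either $S'$ meets $T$, or $m\in W$ and so $m\le w$. In both cases $p(m,S')\le q(w,T)$. Hence $x\le q(w,T)$.

If $x\le q(n,T')$, then either $T'$ meets $S$, or (K1) gives $m\le n$ for every $m\in W$ and so $w\le n$. In both cases $p(w,S)\le q(n,T')$. Hence $p(w,S)\le x$. ∎

The next lemma says that passing from $M$ to $K$ creates no new nontrivial complementary pairs relative to $0$ and $1$. Recall that $0$ and $1$ are the bounds of $M$, not of $K$.

**Lemma 6.** *Suppose $M$ is at most uniquely complemented. Let $x,y\in K$ satisfy $x\wedge y\le0$ and $x\vee y\ge1$. Suppose that neither $x$ nor $y$ is $\le0$ or $\ge1$. Then $x$ and $y$ belong to $M$ and are complementary in $M$.*

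*Proof.* Apply Lemma 5 with $T=\emptyset$, and also its dual. We obtain $x^+,x^-,y^+,y^-\in N$ and small sets $S,T,S',T'$ such that
$$
\begin{aligned}
p(x^+,S)&\le x\le x^+, &\qquad x^-&\le x\le q(x^-,T),\\
p(y^+,S')&\le y\le y^+, &\qquad y^-&\le y\le q(y^-,T').
\end{aligned}
$$
By (K3), $p(x^+\wedge y^+,S\cup S')\le x\wedge y\le0$. So $x^+\wedge y^+\le0$ by (1). Neither $x^+$ nor $y^+$ is $\le0$, and therefore neither of them is $\top$. Thus $x^+,y^+\in M$ and $x^+\wedge y^+=0$. Dually, $x^-,y^-\in M$ and $x^-\vee y^-=1$.

Since $x^-\le x^+$ and $y^-\le y^+$, both $x^-$ and $x^+$ are complements of $y^-$ in $M$. Hence $x^-=x=x^+$. By symmetry, $y^-=y=y^+$. ∎

## 3. Proof of Theorem A

From now on $M$ is at most uniquely complemented. The symbols $\wedge$ and $\vee$ without subscripts refer to $K$, as do ${\downarrow}z=\{x:x\le z\}$ and ${\uparrow}z=\{x:x\ge z\}$.

An *old pair* is a set $\{m,m'\}\subseteq M\setminus\{0,1\}$ whose two elements are complementary in $M$. Distinct old pairs are disjoint.

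### The construction

By Lemma 4, we can fix a sequence $(a_\alpha)_{\alpha<\kappa}$ in which every element of $K$ occurs $\kappa$ times. Write
$$d_\alpha=a_\alpha\wedge u_\alpha,\qquad e_\alpha=a_\alpha\vee u_\alpha .$$
Define a set $A\subseteq\kappa$ by recursion. Given $A\cap\alpha$, put $\alpha$ in $A$ if and only if all of the following hold.

**(A1)** $a_\alpha\in K_\alpha$.

**(A2)** $a_\alpha\not\le0$ and $a_\alpha\not\ge1$, and for every $\beta\in A\cap\alpha$ we have $a_\alpha\not\le d_\beta$ and $a_\alpha\not\ge e_\beta$.

**(A3)** $a_\alpha$ belongs to no old pair, and to no set $\{a_\beta,u_\beta\}$ with $\beta\in A\cap\alpha$.

The sets $\{a_\alpha,u_\alpha\}$ with $\alpha\in A$ are the *new pairs*. Define
$$
D={\downarrow}0\ \cup\bigcup_{\alpha\in A}{\downarrow}d_\alpha,\qquad
U={\uparrow}1\ \cup\bigcup_{\alpha\in A}{\uparrow}e_\alpha,\qquad
C=K\setminus(D\cup U).
$$
Since $D$ is a down-set and $U$ is an up-set, $C$ is convex in $K$. The required lattice is
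$$L=C\cup\{\bot,\top\},$$
with the order inherited from $K$.

For $\alpha\in A$, conditions (A1) and (A2) and Lemma 3 give
$$
d_\alpha,e_\alpha\in K_{\alpha+1},\qquad\text{and}\qquad a_\alpha\text{ is incomparable with }u_\beta\text{ for all }\beta\ge\alpha. \tag{4}
$$

### Completeness

**Lemma 7.** *$L$ is a complete lattice. For nonempty $Z\subseteq C$, the element $\bigvee Z$ of $K$ lies in $C\cup U$. The join of $Z$ in $L$ is $\bigvee Z$ if this lies in $C$, and is $\top$ otherwise. The dual holds for meets. In particular, $x,y\in C$ are complementary in $L$ if and only if $x\wedge y\in D$ and $x\vee y\in U$.*

*Proof.* Let $s=\bigvee Z$. As $s$ lies above an element of $C$, we have $s\notin D$. If $s\in C$, then $s$ is the least upper bound of $Z$ in $L$. If $s\in U$, then every upper bound of $Z$ in $K$ lies in $U$, so $\top$ is its only upper bound in $L$. Meets are dual. The empty set, and sets containing $\bot$ or $\top$, cause no difficulty. ∎

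### Existence of complements

**Lemma 8.** *$C$ contains $M\setminus\{0,1\}$ and all $u_\gamma$ with $\gamma<\kappa$. The old and new pairs together partition $C$ into two-element sets.*

*Proof.* By Lemma 3(c) with $J=\emptyset$, every element of $M$ is incomparable with every $u_\gamma$. Since $d_\beta\le u_\beta\le e_\beta$, it follows that $M\setminus\{0,1\}\subseteq C$.

It also follows that $u_\gamma\not\le0$. If $u_\gamma\le d_\beta$ with $\beta\in A$, then $\gamma=\beta$ and $u_\beta\le a_\beta$, contrary to (4). So $u_\gamma\notin D$, and dually $u_\gamma\notin U$.

Let $\alpha,\beta\in A$. The inequalities $a_\alpha\le d_\beta$ and $a_\alpha\ge e_\beta$ are excluded by (A2) when $\beta<\alpha$, and by (4) when $\beta\ge\alpha$. Condition (A2) also excludes $a_\alpha\le0$ and $a_\alpha\ge1$. So $a_\alpha\in C$. Thus all pairs lie in $C$.

Next we check disjointness. Let $\alpha,\beta\in A$. We have $a_\alpha\ne u_\beta$, by (A3) if $\beta<\alpha$ and by (4) otherwise. If $\alpha\ne\beta$, then $u_\alpha\ne u_\beta$, and $a_\alpha\ne a_\beta$ by (A3). So the new pairs are disjoint two-element sets. They are disjoint from the old pairs by (A3) and because $u_\alpha\notin M$.

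Finally, suppose $x\in C$ belongs to no pair. By Lemma 4, $x\in K_\alpha$ for all sufficiently large $\alpha<\kappa$. Choose such an $\alpha$ with $a_\alpha=x$. Then (A1)–(A3) hold, so $\alpha\in A$ and $x$ belongs to a new pair. This is a contradiction. ∎

By Lemma 7 and the definitions of $D$ and $U$, the two members of each pair are complementary in $L$. So $L$ is complemented.

### Uniqueness of complements

**Lemma 9.** *If $x,y\in C$ satisfy $x\wedge y\in D$ and $x\vee y\in U$, then $\{x,y\}$ is an old pair or a new pair.*

*Proof.* By the definitions of $D$ and $U$, one of four cases occurs.

*Case 1: $x\wedge y\le0$ and $x\vee y\ge1$.* Then $\{x,y\}$ is an old pair, by Lemma 6.

*Case 2: $x\wedge y\le d_\alpha$ for some $\alpha\in A$, and $x\vee y\ge1$.* Since $x\wedge y\le u_\alpha$, by Lemma 2 we may assume $x\le u_\alpha$. Then $1\le y\vee u_\alpha$. As $1\in K_\emptyset$, cancellation gives $1\le y$. This contradicts $y\in C$.

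*Case 3: $x\wedge y\le0$, and $x\vee y\ge e_\beta$ for some $\beta\in A$.* This is impossible, dually to Case 2.

*Case 4: $x\wedge y\le d_\alpha$ and $x\vee y\ge e_\beta$ for some $\alpha,\beta\in A$.* By Lemma 2 we may assume $x\le u_\alpha$. By the same lemma, $u_\beta\le x$ or $u_\beta\le y$.

Suppose $u_\beta\le y$. There are three possibilities.

- If $\alpha=\beta$, then $x\le y$, so $x=x\wedge y\in D$.
- If $\alpha<\beta$, then $x\wedge u_\beta\le x\wedge y\le d_\alpha$. Since $d_\alpha\in K_{\alpha+1}$, cancellation of $u_\beta$ gives $x\le d_\alpha$. So $x\in D$.
- If $\beta<\alpha$, then $e_\beta\le x\vee y\le u_\alpha\vee y$. Since $e_\beta\in K_{\beta+1}$, cancellation of $u_\alpha$ gives $e_\beta\le y$. So $y\in U$.

Each of these contradicts $x,y\in C$.

Therefore $u_\beta\le x\le u_\alpha$. This forces $\beta=\alpha$ and $x=u_\alpha$. The hypotheses of Case 4 now give
$$y\wedge u_\alpha\le a_\alpha\le y\vee u_\alpha .$$
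Since $a_\alpha\in K_\alpha$, cancellation on both sides gives $y=a_\alpha$. So $\{x,y\}$ is a new pair. ∎

**Proof of Theorem A.** By Lemma 7, $L$ is a complete lattice. As in any bounded lattice, each of the bounds $\bot,\top$ has the other as its only complement. By Lemmas 7–9, each element of $C$ has exactly one complement, namely the other member of its pair. So $L$ is uniquely complemented.

Define $h:M\to L$ by $h(0)=\bot$, $h(1)=\top$, and $h(m)=m$ otherwise. By Lemma 8 this is a well-defined order embedding.

Let $Z\subseteq M\setminus\{0,1\}$ be nonempty, and let $s$ be its join in $M$. By Lemma 1, $s$ is also its join in $K$. If $s\ne1$ then $s\in C$, and if $s=1$ then $s\in U$. In both cases, Lemma 7 shows that the join of $Z$ in $L$ is $h(s)$. Since $h$ also preserves both bounds, it preserves all joins. Dually it preserves all meets. ∎

## 4. Proof of Corollary B

We use the standard properties of the MacNeille completion $\overline P$ of a lattice $P$. The lattice $P$ is both join-dense and meet-dense in $\overline P$, and the inclusion preserves all existing joins and meets.

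**(1)** Let $M$ be $\overline P$ with a new least element and a new greatest element. The inclusion $P\to M$ preserves all existing nonempty joins and meets. Only the two bounds of $M$ have complements, so Theorem A applies.

**(2)** Necessity is clear. Let $P$ be bounded and at most uniquely complemented, and let $M$ be its complete lattice of nonempty ideals. The map $a\mapsto{\downarrow}a$ is a $\{0,1\}$-embedding of $P$ in $M$. By Theorem A, it suffices to show that $M$ is at most uniquely complemented.

Let $I,J$ be complementary ideals. There are $a\in I$ and $b\in J$ with $a\vee b=1$. For any $c\in I$, both $a$ and $a\vee c$ are complements of $b$, because $I\cap J=\{0\}$. So $c\le a$. Hence $I={\downarrow}a$, and symmetrically $J={\downarrow}b$. Thus $I$ determines $a$, which determines its complement $b$, which determines $J$.

**(3)** If $\overline P$ is at most uniquely complemented, apply Theorem A to it.

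Conversely, suppose $P\subseteq L$, where $L$ is complete and uniquely complemented, and the inclusion preserves the bounds and all existing joins and meets. Define $f:\overline P\to L$ by
$$f(c)=\bigvee\nolimits_L\{a\in P:a\le c\}.$$
If $a\le c\le b$ with $a,b\in P$, then $a\le f(c)\le b$.

If $c\not\le d$ in $\overline P$, there are $a,b\in P$ with $a\le c$, $d\le b$ and $a\not\le b$. It follows that $f(c)\not\le f(d)$. So $f$ is injective.

Now let $c,d$ be complementary in $\overline P$. The elements of $P$ lying below $c$ or below $d$ have join $1$ in $P$, and hence in $L$. So $f(c)\vee_Lf(d)=1$. The elements of $P$ lying above $c$ or above $d$ have meet $0$ in $P$, and hence in $L$. So $f(c)\wedge_Lf(d)=0$.

Thus $f$ is an injection that preserves complementary pairs. Hence $\overline P$ is at most uniquely complemented. ∎

## 5. Size and local structure

We return to the lattices $K$ and $L$ of Sections 2 and 3.

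**Lemma 10.** *$K\in\mathbf V(M)$.*

*Proof.* The lattice $N$ embeds in the product of $M$ and a three-element chain $c_0<c_1<c_2$, by
$$\bot\mapsto(0,c_0),\qquad m\mapsto(m,c_1),\qquad\top\mapsto(1,c_2).$$
As $M$ is nontrivial, $\mathbf V(M)$ contains all distributive lattices, so $N\in\mathbf V(M)$. It remains to show that every lattice inequality valid in $N$ is valid in $K$.

For disjoint small sets $S,T$, say that $(S,T)$ *gives $x\in K$ the value $w\in N$* if
$$p(w,S)\le x\le q(w,T).$$
By (K3), this persists when $S$ is enlarged to a small set disjoint from $T$.

Suppose $(S,T)$ gives $x$ the value $v$ and $y$ the value $w$. Then $p(v\wedge w,S)\le x\wedge y$ by (K3). If $p(m,S')\le x\wedge y$ and $S'\cap T=\emptyset$, then $m\le v\wedge w$ by (K1). Hence $x\wedge y\le q(v\wedge w,T)$. So $(S,T)$ gives $x\wedge y$ the value $v\wedge w$. Dually, it gives $x\vee y$ the value $v\vee w$.

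Let $s,t$ be lattice terms such that $s\le t$ holds identically in $N$. Suppose $s(\bar x)\not\le t(\bar x)$ for some $\bar x=(x_1,\dots,x_k)$ in $K$. By (K1) and (K2), there are $m\not\le n$ in $N$ and disjoint $S,T$ with
$$p(m,S)\le s(\bar x),\qquad t(\bar x)\le q(n,T).$$
By Lemma 5 we may enlarge $S$, keeping it small and disjoint from $T$, so that $(S,T)$ gives each $x_j$ a value $w_j$. It then gives $s(\bar x)$ and $t(\bar x)$ the values $s(\bar w)$ and $t(\bar w)$. Therefore
$$p(m,S)\le q(s(\bar w),T),\qquad p(t(\bar w),S)\le q(n,T).$$
By (K1), $m\le s(\bar w)\le t(\bar w)\le n$, a contradiction. ∎

**Proof of Theorem C.**

**(1)** The set $A$ is nonempty, because $u_0\in C\setminus M$ belongs to a new pair. Fix $\alpha\in A$. Choose $\gamma>\alpha$ with $a_\gamma=\bot$, so that $\gamma\notin A$. Put $a=a_\alpha$ and $b=a\vee u_\gamma$.

We claim that $b\in C$. We have $b\notin D$, since $b\ge a$ and $a\in C$. If $1\le b$, then cancellation gives $1\le a$, which is false. Suppose $e_\beta\le b$ with $\beta\in A$. Since $\beta\ne\gamma$, Lemma 2 gives $u_\beta\le a$. So $\beta<\alpha$ and $e_\beta\in K_\alpha$, by (4). Cancellation of $u_\gamma$ now gives $e_\beta\le a$, which is false. This proves the claim.

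Let $c=e_\alpha\wedge b$. Then $a\le c\le b$, so $c\in C$ by convexity. Also $u_\alpha\wedge_Lb\le u_\alpha\wedge b\le c$. If $L$ were modular, we would have
$$b=(a\vee_Lu_\alpha)\wedge_Lb=a\vee_L(u_\alpha\wedge_Lb)\le c\le e_\alpha .$$
Then $u_\gamma\le e_\alpha\in K_{\alpha+1}$, so $e_\alpha=\top$ by Lemma 3. Cancelling $u_\alpha$ in $\top\le a\vee u_\alpha$ gives $a=\top$, a contradiction.

**(2)** For $x\le y$ in $C$, convexity shows that the interval $[x,y]$ is the same ordered set in $L$ as in $K$. Now apply Lemma 10.

**(3)** Let $G\subseteq L$ have at most $k$ elements, and let $H$ be the sublattice of $K$ generated by $G$. By Lemma 10, $|H|\le|F_M(k)|$. By Lemma 7, $(H\cap C)\cup\{\bot,\top\}$ is a sublattice of $L$ containing $G$.

**(4)** The set $L$ contains every $u_\gamma$ and is contained in $K$. So $|L|=\kappa=2^\mu$, by Lemma 4. ∎

**Proof of Corollary D.** Apply Theorem C with $M$ the two-element chain, so that $\mathbf V(M)$ is the variety of distributive lattices. This gives all the stated properties of $L$ except local finiteness of $\mathbf V(L)$.

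For each $k$, Theorem C(3) gives a finite bound on the size of the $k$-generated sublattices of $L$. So, up to isomorphism, there are only finitely many such sublattices with a distinguished generating $k$-tuple. The free lattice on $k$ generators in $\mathbf V(L)$ embeds in their product, and is therefore finite.

For the lower bound we use the theorem of Bandelt and Padmanabhan [2]: *a uniquely complemented lattice in which every nontrivial interval contains a covering pair is distributive.*

A nondistributive uniquely complemented lattice therefore has a nontrivial interval with no covering pair. That interval contains a strictly increasing family $(c_t)_{t\in\mathbb Q}$. If the lattice is complete, then
$$r\longmapsto\bigvee\{c_t:t\in\mathbb Q,\ t<r\}$$
is an injection of $\mathbb R$ into it. So the lattice has at least $2^{\aleph_0}$ elements. ∎
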